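\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\title{Nonlinear radiative transfer and speckle instability\\ for many resonant scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Foldy--Lax system for a Poisson cloud of about $\kappa^2$ nonlinear resonant scatterers, as the wave number $\kappa$ tends to infinity. We prove that the scatterers respond as if driven by a Gaussian field, whose mean and covariance solve a closed nonlinear transfer system. This system also gives the speckled far field. The result holds at any optical thickness and with no smallness assumption on the nonlinearity. It covers time-dependent resonators, lossless or amplifying, on any bounded time interval, and small balls with a dissipative nonlinear impedance.

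We then prove, for this model, the speckle instability predicted in the physics literature in 2000. Under steady illumination, a thin cloud of lossless Kerr resonators relaxes exponentially. A thick cloud of the same resonators never approaches a steady state in the limit dynamics, however weak the nonlinearity, although each resonator is stable on its own.
\end{abstract}

\section{Introduction and statement of the results}

Let $\Omega\subset\mathbb R^3$ be a ball and $d\mu=\rho\,dy$ a nonzero measure on it, with $\rho\ge0$ bounded and extended by zero. Let $z_1,\dots,z_M$ be the points of a Poisson process $\eta$ of intensity $\kappa^2\mu$. A plane wave $he^{i\kappa\theta\cdot x}$, $\theta\in\Sp$, falls on scatterers placed at these points. If they radiate with amplitudes $Q_m$, the exciting fields and the far field are
\begin{equation}\label{FL}
U_m=he^{i\kappa\theta\cdot z_m}+\sum_{j\ne m}\frac{e^{i\kappa|z_m-z_j|}}{\kappa|z_m-z_j|}Q_j,
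\qquad U^\infty(\hat x)=\frac1\kappa\sum_m e^{-i\kappa\hat x\cdot z_m}Q_m .
\end{equation}
A resonant scatterer has a cross section of order $\kappa^{-2}$, so the optical thickness stays of order one as $\kappa\to\infty$. We close the system by a nonlinear law $Q_m=F(U_m)$. In order to include time dependence, we let $h,U_m,Q_m$ lie in a separable complex Hilbert space $\HH$. Inner products are linear in the first argument, and $v\otimes v$ is the operator $w\mapsto\langle w,v\rangle v$.

\begin{definition}\label{adm}
A map $F:\HH\to\HH$ is \emph{admissible} if:
\begin{enumerate}
\item it is $C^1$ over $\mathbb R$, and $F(e^{is}v)=e^{is}F(v)$ for real $s$;
\item for some $\gamma>0$ and all $v,v'$,
\begin{equation}\label{mono}
\Im\langle F(v)-F(v'),v-v'\rangle\ge(1+\gamma)|F(v)-F(v')|^2;
\end{equation}
\item it is a bi-Lipschitz map of $\HH$ onto a separable Hilbert space $\mathcal V$ continuously embedded in $\HH$.
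\end{enumerate}
We write $Z=F^{-1}$, and $\partial F$ for the complex-linear part of the derivative of $F$.
\end{definition}

\begin{definition}\label{transfer}
Let $u\in L^2(\mu;\HH)$, and let $I(x)$ be nonnegative operators with $\mu$-integrable trace. With $\xi_x$ a centered circular Gaussian vector of covariance $I(x)$, put
\[
\Pi=\E F(u+\xi_x),\qquad \chi=\E\,\partial F(u+\xi_x),\qquad \Sigma=\E[F(u+\xi_x)\otimes F(u+\xi_x)].
\]
Let $P(y,\omega,r)$ solve $\partial_rP=2\pi i(\rho\chi)(y+r\omega)P$ with $P=1$ at $r=0$. We write $P(x,y)$ for its value when $x=y+r\omega$, $\omega\in\Sp$. The \emph{transfer system} is
\begin{equation}\label{RT}
u(x)=h+2\pi i\int_0^\infty(\rho\Pi)(x-r\theta)\,dr,\qquad
I(x)=\int\frac{P(x,y)\Sigma(y)P(x,y)^*}{|x-y|^2}\,d\mu(y).
\end{equation}
Its outputs are
\[
U_0^\infty(\hat x)=\kappa\int e^{i\kappa(\theta-\hat x)\cdot y}\Pi(y)\,d\mu(y),\qquad
I^\infty(\hat x)=\int P(y,\hat x,\infty)\Sigma(y)P(y,\hat x,\infty)^*\,d\mu(y).
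\]
\end{definition}

System \eqref{RT} is the integrated form of
\[
\theta\cdot\nabla u=2\pi i\rho\Pi,\qquad
\omega\cdot\nabla W=2\pi i\rho(\chi W-W\chi^*)+\rho\Sigma,\qquad I=\int_{\Sp}W\,d\omega .
\]
By a \emph{test function} we mean a continuous real function $\varphi$ on $\bar\Omega\times\HH$ or $\Sp\times\HH$ such that $|\varphi(x,v)-\varphi(x,v')|\le C(1+|v|+|v'|)|v-v'|$.

\begin{theorem}\label{main}
Let $F$ be admissible and $h\in\HH$. The system \eqref{FL} with $Q_m=F(U_m)$ has a unique solution, and so has the transfer system. For every test function, as $\kappa\to\infty$,
\begin{align}
\kappa^{-2}\sum_m\varphi(z_m,e^{-i\kappa\theta\cdot z_m}Q_m)&\longrightarrow\int\E\,\varphi\big(x,F(u(x)+\xi_x)\big)\,d\mu(x),\label{near}\\
\int_{\Sp}\varphi\big(\hat x,U^\infty(\hat x)-U_0^\infty(\hat x)\big)\,d\hat x&\longrightarrow\int_{\Sp}\E\,\varphi(\hat x,\xi^\infty_{\hat x})\,d\hat x\label{far}
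\end{align}
in probability. Here $\xi^\infty_{\hat x}$ is centered circular Gaussian with covariance $I^\infty(\hat x)$.
\end{theorem}

The following corollary gives two applications. In the first, the $Q_m$ are slowly varying envelopes and the travel time across the cloud is neglected.

\begin{corollary}\label{cor}
{\rm(a)} Let $f:\mathbb C\to\mathbb C$ be $C^1$ over $\mathbb R$, Lipschitz, and satisfy $f(e^{is}q)=e^{is}f(q)$. For every $T>0$ and $h\in\HH=L^2(0,T)$, the conclusions of Theorem \ref{main} hold for the resonators
\begin{equation}\label{dyn}
\dot Q_m=f(Q_m)+iU_m,\qquad Q_m(0)=0 .
\end{equation}

{\rm(b)} Let $\Lambda(q)=\lambda_0(|q|)q$ be $C^1$ and Lipschitz on $\mathbb C$, with $\Im[(\Lambda(q)-\Lambda(q'))\overline{(q-q')}]\ge\gamma|q-q'|^2$ for some $\gamma>0$. Consider the Helmholtz scattering problem outside the balls $D_m$ of centers $z_m$ and radius $a=o(\kappa^{-2})$, with the impedance condition
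\[
\partial_\nu U+\big(a^{-1}+\kappa\lambda_0(\kappa a|U|)\big)U=0\quad\text{on }\partial D_m .
\]
With probability tending to one it has a unique solution. Its far field, the coefficient of $e^{i\kappa|x|}/|x|$, satisfies \eqref{far} with $\HH=\mathbb C$ and $Z(q)=-iq-\Lambda(q)$.
\end{corollary}

Now consider resonators which lose energy only by radiation:
\begin{equation}\label{kerr}
f(q)=(-1+i\varpi(|q|))q,\qquad \varpi\text{ real and nonconstant},\qquad \sup_r r|\varpi'(r)|<2 .
\end{equation}
The last condition makes an isolated resonator relax exponentially to a unique steady state. An example is the saturable Kerr law $\varpi=\varpi_0+\varpi_1r^2/(1+r^2)$ with $0<|\varpi_1|<4$.

\begin{theorem}[Speckle instability]\label{inst}
Let $f$ satisfy \eqref{kerr} and have bounded continuous derivatives of orders one and two. Let $\Omega$ be the unit ball, $\rho=b/4\pi$ in $\Omega$, and $h\ne0$ constant in time. For the solution of \eqref{FL}, \eqref{dyn} and all $t,\tau\ge0$, the limit
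\[
N(t,\tau)=\lim_{\kappa\to\infty}\kappa^{-2}\sum_m\int_t^{t+1}|Q_m(s+\tau)-Q_m(s)|^2\,ds
\]
exists in probability and is deterministic. There are $0<b_0<b_1$, depending only on $f$ and $h$, such that:
\begin{enumerate}
\item if $b\le b_0$, then $N(t,\tau)\le Ce^{-ct}$ for all $t,\tau$, with $c>0$;
\item if $b\ge b_1$, there are $\tau,\delta>0$ such that $N(t,\tau)\ge\delta$ for every $t\ge0$.
\end{enumerate}
\end{theorem}

The finite system in Theorem \ref{inst} always has an equilibrium. Indeed, its vector field points inward on large spheres by \eqref{flux} below, and Brouwer's theorem applies. The theorem says that a thick cloud stays away from all its equilibria.

We now compare these results with the literature.
\begin{enumerate}
\item Challa and Sini \cite{CS} study the Foldy--Lax approximation for many small bodies with linear impedances, at a bounded frequency, with a view to designing equivalent media. For balls of radius $a$ their scattering coefficient has a pole at the impedance $1/a$. Corollary \ref{cor}(b) works at that pole, with a nonlinear impedance and a growing frequency. There an equivalent medium accounts only for the forward peak $U_0^\infty$, and the remaining speckle is of order one.
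\item For linear $F$, system \eqref{RT} goes back to Foldy \cite{F}. Linear kinetic limits for time-dependent waves are proved in \cite{EY,EE,LS}. For nonlinear point scatterers, Wellens and Gr\'emaud \cite{WG} obtained stationary transport equations with Gaussian-averaged coefficients by diagrams. A formal derivation for nonlinear absorption is given in \cite{K}. We know of no published proof of such a nonlinear limit.
\item Spivak and Zyuzin \cite{SZ} and Skipetrov and Maynard \cite{SM} predicted that a weak nonlinearity destabilizes the speckle of a large enough disordered sample. Gr\'emaud and Wellens \cite{GW} observed this numerically for nonlinear point scatterers. Theorem \ref{inst} proves it for the model \eqref{dyn} in the kinetic regime.
\item Several ideas in the proofs come from mean-field disordered systems. Tree expansions and their Gaussian limits appear in \cite{BLM,JP}, self-consistent Gaussian processes in \cite{SCS,BG}, and iteration at fixed covariance in \cite{B}. Our instability criterion is analogous to the de Almeida--Thouless condition \cite{AT} and to the endogeny problem of \cite{AB}. The matrices in those mean-field models have independent entries. Here about $M^2$ entries are determined by $M$ points, and the fields also undergo transport along rays.
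\end{enumerate}

The results have limits. The limit $\kappa\to\infty$ is taken at fixed time and comes without a rate. Corollary \ref{cor}(b) needs absorption. Theorem \ref{inst} concerns the amplitudes inside the cloud. It does not locate a single threshold between $b_0$ and $b_1$, and it makes no claim about Lyapunov exponents.

Section \ref{brief} outlines the arguments. Theorem \ref{main} is proved in Section \ref{detail}, the corollary in Section \ref{pcor}, and Theorem \ref{inst} in Section \ref{pinst}. The appendix treats the solvability of the algebraic system.

\section{A brief description of the proofs}\label{brief}

\begin{enumerate}
\item Inequality \eqref{mono} and the flux identity give a stability estimate independent of the positions. It is therefore enough to construct a trial solution with small residual.
\item We solve a limit equation $A=F(h+\LL A)$ on a Gaussian space indexed by trees. The mean and covariance of $h+\LL A$ solve \eqref{RT}.
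\item Each tree also defines a multiple Poisson integral of the cloud. By the Riemann--Lebesgue lemma, these integrals have the same asymptotic moments as their Gaussian counterparts, and the Foldy--Lax matrix acts on them as $\LL$. Finitely many trees then give the trial solution, so no infinite series of diagrams has to be summed.
\item In a lossless cloud, intensity is conserved at each scattering, while the mean square of a small perturbation is amplified. In a thick cloud this gain exceeds the leakage through the boundary. An almost steady state would then depend on arbitrarily deep levels of the trees, which is impossible for an element of $L^2$.
\end{enumerate}

\section{The detailed proof of Theorem \ref{main}}\label{detail}

\subsection{The algebraic system}

Let $X$ be the disjoint union of $\bar\Omega$ and $\Sp$, carrying the measure $\nu$ equal to $\mu$ on $\bar\Omega$ and $d\hat x$ on $\Sp$. For $x\in\bar\Omega$ and $\hat x\in\Sp$ define
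\[
\psi(x,y)=|x-y|-\theta\cdot(x-y),\quad g(x,y)=\frac{e^{i\kappa\psi(x,y)}}{|x-y|},\qquad
\psi(\hat x,y)=(\theta-\hat x)\cdot y,\quad g(\hat x,y)=e^{i\kappa\psi(\hat x,y)}.
\]
With $q_m=e^{-i\kappa\theta\cdot z_m}Q_m$, the system becomes $q=F(h+Gq)$ and $U^\infty=G^\infty q$, where
\[
(Gq)_m=\kappa^{-1}\sum_{j\ne m}g(z_m,z_j)q_j,\qquad G^\infty q(\hat x)=\kappa^{-1}\sum_jg(\hat x,z_j)q_j .
\]
We use the norm $\|q\|^2=\kappa^{-2}\sum|q_m|^2$. The average of $e^{i\kappa\hat x\cdot z}$ over $\Sp$ is $\sin(\kappa|z|)/(\kappa|z|)$, so
\begin{equation}\label{flux}
\Im\langle q,Gq\rangle=\|q\|^2-\tfrac1{4\pi}\|G^\infty q\|^2_{L^2(\Sp)} .
\end{equation}

\begin{lemma}\label{solve}
Let $L$ be a bounded linear operator on an $L^2$ space of $\HH$-valued functions, with $\mathcal R(q):=\|q\|^2-\Im\langle q,Lq\rangle\ge0$. For every $k$ in this space, $q=F(k+Lq)$ has a unique solution. The solutions for $k$ and $k'$ satisfy
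\[
\gamma\|q-q'\|^2+\mathcal R(q-q')\le\gamma^{-1}\|k-k'\|^2 .
\]
\end{lemma}

The proof is in the appendix. The lemma applies to $L=G$ by \eqref{flux}.

\subsection{The limit equation}

Fix an orthonormal basis $(e_k)$ of $L^2(\mu)$ consisting of real polynomials. A \emph{tree} is defined inductively as a finite, possibly empty, multiset of \emph{branches} $(s,k,T')$, where $s=\pm$, $k\in\mathbb N$ and $T'$ is a tree. We picture it as a rooted graph whose non-root vertices carry a sign and a label. Let $|T|$ be the number of these vertices.

On an auxiliary probability space, take independent centered circular Gaussians $\zeta_{k,T}$ that generate its $\sigma$-field. Put
\[
H_T=\ :\!\!\prod_{(s,k,T')\in T}\!\!\zeta_{k,T'}^{s}\!:\,,\qquad H_\emptyset=1,\qquad \E|\zeta_{k,T}|^2=\E|H_T|^2 .
\]
Here $\zeta^+=\zeta$, $\zeta^-=\bar\zeta$, the colons denote the Wick product, and the variances are fixed by induction on $|T|$. The $H_T$ form an orthogonal basis of $L^2(\mathbb P)$; see \cite{J}.

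Let $\XX=L^2(\mu\otimes\mathbb P;\HH)$. The rule $\Xi(e_kH_Tv)=\zeta_{k,T}v$ defines an isometry $\Xi:\XX\to L^2(\mathbb P;\HH)$. Each $\Xi\phi$ is circular Gaussian, with covariance $\int\E[\phi\otimes\phi]\,d\mu$. Moreover,
\begin{equation}\label{ibp}
\Xi^*F(v+\Xi\phi)=\big(\E\,\partial F(v+\Xi\phi)\big)\phi\qquad(v\in\HH).
\end{equation}
To see this, let $\zeta$ be one of the $\zeta_{k,T}$. Write $\Xi\phi$ as a multiple of $\zeta$ plus an independent vector, and use $\E[\Phi(\zeta)\bar\zeta]=\E|\zeta|^2\,\E\,\partial_\zeta\Phi$.

For $A\in\XX$ put $A^\flat(x,y)=(\Xi^*A(x))(y)$ and
\[
\beta_A(y,\omega,r)=A(y)+2\pi i\int_0^r\rho(y+r'\omega)A^\flat(y+r'\omega,y)\,r'\,dr' .
\]
As for $P$, we also write $\beta_A(x,y)$. Define
\begin{equation}\label{L}
\LL A(x)=2\pi i\int_0^\infty(\rho\,\E A)(x-r\theta)\,dr+\Xi\Big[\frac{\beta_A(x,\cdot)}{|x-\cdot|}\Big],\qquad
\LL^\infty A(\hat x)=\Xi\big[\beta_A(\cdot,\hat x,\infty)\big].
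\end{equation}
Cauchy--Schwarz in polar coordinates about $y$ shows that both operators are bounded. It also gives $\|\LL\|\le C(\|\rho\|_\infty^{1/2}+\|\rho\|_\infty)$, with $C$ depending only on $\Omega$.

Suppose that $\partial_r\beta=2\pi i\rho\,r\,\phi(y+r\omega,y)$ and $\beta=A(y)$ at $r=0$. Then $\partial_r|\beta|^2=-4\pi\rho\,r\Im\langle\phi,\beta\rangle$, and hence
\begin{equation}\label{ray}
\Im\iint\E\Big\langle\phi(x,y),\frac{\beta(x,y)}{|x-y|}\Big\rangle d\mu(x)\,d\mu(y)
=\|A\|^2-\frac1{4\pi}\iint\E|\beta(y,\omega,\infty)|^2\,d\omega\,d\mu(y).
\end{equation}
The same computation on lines parallel to $\theta$ shows that the first term of $\LL A$ contributes a nonpositive amount to $\Im\langle A,\LL A\rangle$. Thus $\Im\langle A,\LL A\rangle\le\|A\|^2$. By Lemma \ref{solve}, there is a unique $A_*\in\XX$ with
\begin{equation}\label{tree}
A_*=F(h+\LL A_*).
\end{equation}

\begin{proposition}\label{ident}
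The mean and covariance of the Gaussian vector $h+\LL A_*(x)$ form the unique solution of \eqref{RT}. Moreover $\E A_*=\Pi$, and $\LL^\infty A_*(\hat x)$ has covariance $I^\infty(\hat x)$.
\end{proposition}

\begin{proof}
Define $\Pi,\chi,\Sigma,P$ from this mean and covariance. By \eqref{ibp}, $A_*^\flat(x,y)=\chi(x)\beta_{A_*}(x,y)/|x-y|$. Hence $\beta_{A_*}=PA_*(y)$, and \eqref{L} gives \eqref{RT} and the last two assertions.

Conversely, let $(u,I)$ be any solution of \eqref{RT}. Let $\XX_\Sigma$ be the closed set of $A\in\XX$ with $\E[A\otimes A]=\Sigma$ almost everywhere. It is nonempty, since $\Sigma(y)^{1/2}$ applied to a white noise built from the $\zeta_{k,T}$ belongs to it. Put
\begin{equation}\label{xiA}
\xi_A(x)=\Xi\big[P(x,\cdot)A/|x-\cdot|\big],\qquad \mathcal TA=F(u+\xi_A).
\end{equation}
For $A\in\XX_\Sigma$ the covariance of $\xi_A$ is $I$. So $\mathcal T$ preserves $\XX_\Sigma$, and \eqref{ibp} holds with the same $\chi$ for all such $A$. We apply \eqref{mono}, then \eqref{ibp}, then \eqref{ray} with $\beta=P(A-A')$, and obtain
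\[
(1+\gamma)\|\mathcal TA-\mathcal TA'\|^2\le\Im\langle\mathcal TA-\mathcal TA',\xi_{A-A'}\rangle\le\|A-A'\|^2 .
\]
Thus $\mathcal T$ has a fixed point $A$. It satisfies $\E A=\Pi$ and $\beta_A=PA$, so $h+\LL A=u+\xi_A$. Therefore $A=A_*$, which determines $(u,I)$.
\end{proof}

\subsection{Tree polynomials of the cloud}

For $\phi\in L^2(\mu^n)$, not necessarily symmetric, let
\[
J_n(\phi)=\kappa^{-n}\sum_{S\subset\{1,\dots,n\}}(-\kappa^2)^{n-|S|}\sum_{y_S}\int\phi\,d\mu^{n-|S|}(y_{S^c}),
\]
where $y_S$ runs over tuples of distinct points of $\eta$. This is the multiple Wiener--It\^o integral divided by $\kappa^n$. The definition gives
\begin{align}
J_n(\phi)(\eta+\delta_x)-J_n(\phi)(\eta)&=\kappa^{-1}\sum_{v=1}^nJ_{n-1}(\phi|_{y_v=x}),\label{add}\\
\kappa^{-1}\sum_{y\in\eta}J_n(\phi(y,\cdot))(\eta-\delta_y)&=J_{n+1}(\phi)+\kappa J_n\Big(\int\phi(y,\cdot)\,d\mu(y)\Big).\label{sum}
\end{align}
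We use three standard facts \cite[Chapters 4 and 12]{LP}.
\begin{itemize}
\item $\E|J_n(\phi)|^2\le n!\,\|\phi\|^2_{L^2(\mu^n)}$.
\item For bounded $\phi_i$, $\E\prod_iJ_{n_i}(\phi_i)$ is a sum over the pairings of all variables in which partners belong to different factors, up to an error $O(\kappa^{-1}\prod\|\phi_i\|_\infty)$. A pairing contributes the integral of $\prod\phi_i$ against $\mu$, with partners identified. The error comes from partitions with larger blocks.
\item The Mecke formula $\E\sum_{y\in\eta}\Phi(y,\eta-\delta_y)=\kappa^2\int\E\Phi(y,\eta)\,d\mu(y)$ holds, as does its two-point version.
\end{itemize}

For a non-root vertex $v$ of a tree $T$, let $k(v)$ be its label and $v^-$ its parent. Let $s_v$ be the product of the signs on the path from the root to $v$. With $y_{\rm root}=x\in X$, define
\[
E_T(x;\mathbf y)=\prod_ve_{k(v)}(y_v)\,e^{i\kappa s_v\psi(y_{v^-},y_v)},\qquad H_T^\kappa(x)=J_{|T|}\big(E_T(x;\cdot)\big).
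\]
Reversing the signs of the branches at the root gives a tree $\bar T$. This operation conjugates both $H_T$ and $H_T^\kappa$.

We shall use the Riemann--Lebesgue lemma in the following form. If $\Psi$ is real, analytic and nonconstant on a connected open set of full measure, then $\int e^{i\kappa\Psi}\phi\to0$ for every integrable $\phi$.

\begin{lemma}\label{mom}
For finitely many trees $T_i,T_j'$ and bounded $\phi$,
\[
\iint\phi(x,x')\,\E\Big[\prod_iH^\kappa_{T_i}(x)\prod_jH^\kappa_{T'_j}(x')\Big]d\nu\,d\nu
\longrightarrow\Big(\iint\phi\,d\nu\,d\nu\Big)\,\E\prod_iH_{T_i}\ \E\prod_jH_{T'_j}.
\]
\end{lemma}

\begin{proof}
Each pairing gives an oscillatory integral over $x$, $x'$ and one point for each pair. Call these variables nodes. Every non-root vertex $v$ gives an edge of sign $s_v$ from the node of $v^-$ to its own node. There are no loops, since partners lie in different factors.

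The integral tends to zero unless its phase is constant. In that case, the signs of the edges joining any two nodes add up to zero. For two finite nodes this follows from the singularity of $|y-y'|$ at $y=y'$. For a root on $\Sp$ it follows by differentiating in $\hat x$ and $y$.

Let $v$ be a child of a root, with partner $v'$. Its edge can only be cancelled by the edge of $v'$. So $v'$ is a child of the same root, $x$ or $x'$, and $s_{v'}=-s_v$.

Suppose now that each vertex of depth at most $n$ has a partner of the same depth, whose parent has the same node as its own parent. Let $w$ have depth $n+1$, parent $v$ and partner $w'$. The edges of $v$ and $v'$ lead to depth $n-1$, so only the edge of $w'$ can cancel that of $w$. The parent of $w'$ is then $v$ or $v'$. It cannot be $v$, because $w$ and $w'$ lie in different factors. Hence it is $v'$, and $s_{w'}=-s_w$.

The surviving pairings therefore match whole branches at the same root by sign-reversing isomorphisms. Conversely, every such pairing has phase zero. By orthonormality of the $e_k$, it contributes $\iint\phi$ if all paired labels agree, and zero otherwise.

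It remains to count these pairings at one root. We first match each branch $(+,k,T)$ with a branch $(-,k,T')$ of another factor, and then pair $T$ with $\bar T'$. By induction on the height, the second step can be done in $\E[H_T\overline{H_{T'}}]=\E[\zeta_{k,T}\overline{\zeta_{k,T'}}]$ ways. Wick's formula then identifies the total with $\E\prod_iH_{T_i}$.
\end{proof}

\begin{lemma}\label{law}
Let $\mathbf H$ and $\mathbf H^\kappa$ be the vectors $(H_T)$ and $(H_T^\kappa)$ indexed by a finite set of trees. Let $\Phi$ be continuous and of polynomial growth. Then, in mean square,
\begin{align*}
\int_{\Sp}\Phi(\hat x,\mathbf H^\kappa(\hat x))\,d\hat x&\longrightarrow\int_{\Sp}\E\,\Phi(\hat x,\mathbf H)\,d\hat x,\\
\kappa^{-2}\sum_m\Phi\big(z_m,\mathbf H^\kappa(z_m)(\eta-\delta_{z_m})\big)&\longrightarrow\int\E\,\Phi(x,\mathbf H)\,d\mu(x).
\end{align*}
\end{lemma}

\begin{proof}
For trees with one branch, the $H_T$ are Gaussian and so are determined by their moments. Any other $H_T$ is a polynomial in these. By Lemma \ref{mom}, the same polynomial identity holds for $H_T^\kappa$ up to an error that vanishes in $L^2$. Consequently, under the normalized product of $\nu\otimes\nu$ with the law of $\eta$, the vector $(x,x',\mathbf H^\kappa(x),\mathbf H^\kappa(x'))$ converges in law to $(x,x',\mathbf H,\mathbf H')$. Here $\mathbf H'$ is an independent copy of $\mathbf H$. All moments are uniformly bounded, so the first two moments of the integral over $\Sp$ converge.

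For the sum, apply the Mecke formula. The diagonal part of the second moment is $O(\kappa^{-2})$. In the remaining part, the added point changes $\mathbf H^\kappa$ by $O(\kappa^{-1})$ in every $L^p$ with $p<\infty$, by \eqref{add}. The same argument therefore applies.
\end{proof}

\subsection{Estimates of the mean-field operator}

For $\phi\in L^2(\Omega;\HH)$ and $x\in X$, put $K\phi(x)=\kappa\int_\Omega g(x,z)\phi(z)\,dz$. We use Agmon's estimate \cite{A},
\[
\|1_\Omega(-\Delta-\kappa^2-i0)^{-1}1_\Omega\|_{L^2\to L^2}\le C/\kappa\qquad(\kappa\ge1).
\]
It shows that $K:L^2(\Omega)\to L^2(\nu)$ is bounded uniformly in $\kappa$. The bound on $\Sp$ follows by taking the imaginary part of the resolvent.

\begin{lemma}\label{wkb}
Let $\phi\in L^2(\Omega;\HH)$, extended by zero. As $\kappa\to\infty$:
\begin{enumerate}
\item $K\phi(x)\to2\pi i\int_0^\infty\phi(x-r\theta)\,dr$ in $L^2(\mu)$.
\item For each $y\in\Omega$, the function $e^{-i\kappa\psi(\cdot,y)}K[\phi e^{i\kappa\psi(\cdot,y)}]$ converges in $L^2(\nu)$. The limit at $x=y+D\omega\in\bar\Omega$ is $2\pi iD^{-1}\int_0^D\phi(y+r\omega)r\,dr$. The limit at $\hat x\in\Sp$ is $2\pi i\int_0^\infty\phi(y+r\hat x)r\,dr$.
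\item Let $\Psi=\sum_{i=1}^ns_i\psi(\cdot,y_i)$, where either $n\ge2$, or $n=1$ and $s_1=-$. Then $K[\phi e^{i\kappa\Psi}]\to0$ in $L^2(\nu)$ for almost every $(y_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By uniform boundedness it suffices to treat dense sets of $\phi$. In parts 1 and 2, take $\phi$ smooth with compact support. In polar coordinates, the three expressions are
\begin{gather*}
\kappa\int_0^\infty r\int_{\Sp}e^{i\kappa r(1-\theta\cdot\omega)}\phi(x-r\omega)\,d\omega\,dr,\qquad
\frac\kappa D\int_0^\infty r\int_{|D-r|}^{D+r}e^{i\kappa(R+r-D)}\tilde\phi(r,R)\,dR\,dr,\\
\kappa\int_0^\infty r^2\int_{\Sp}e^{i\kappa r(1-\hat x\cdot\omega)}\phi(y+r\omega)\,d\omega\,dr .
\end{gather*}
Here $\tilde\phi$ is the azimuthal integral of $\phi$ over the circle $|z-y|=r$, $|z-x|=R$. Integrate by parts once in the cosine of the polar angle, or in $R$. The azimuthal integrals are absolutely continuous, with uniformly bounded variation. The endpoint at which the phase vanishes gives the stated limit. The other terms tend to zero by the Riemann--Lebesgue lemma. They are bounded by $C$, or by $C/D$ in the second expression, so dominated convergence applies.

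For part 3, put $\Theta=\theta\cdot z+\Psi$. Then $\nabla\Theta=\theta+\sum s_i(\omega_i-\theta)$, where $\omega_i=(z-y_i)/|z-y_i|$. The function $|\nabla\Theta|^2-1$ is analytic in $(\omega_i)$. It is not identically zero, since a choice of $\omega_i=\pm\theta$ gives $|\nabla\Theta|=3$. Thus, for almost every $(y_i)$, the set $\{|\nabla\Theta|=1\}\cup\{y_i\}$ is closed and null. Take $\phi$ smooth and compactly supported outside this set. The function $v=\phi e^{i\kappa\Theta}/(1-|\nabla\Theta|^2)$ has compact support, and $(\Delta+\kappa^2)v=\kappa^2\phi e^{i\kappa\Theta}+O(\kappa)$ in $L^2$. Applying the outgoing resolvent gives $K[\phi e^{i\kappa\Psi}]=O(\kappa^{-1})$.
\end{proof}

\subsection{The field of a trial solution}

A \emph{simple field} is a finite sum $A=\sum c_T(x)H_T$ with continuous coefficients. We associate with it
\[
A^\kappa(x)=\sum c_T(x)H_T^\kappa(x),\qquad A^\sharp_m=A^\kappa(z_m)(\eta-\delta_{z_m}).
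\]

\begin{proposition}\label{trial}
Let $A$ be a simple field on $\bar\Omega$ and $\varepsilon>0$. There is a simple field $B$ on $X$ which is within $\varepsilon$ of $\LL A$ on $\bar\Omega$ and of $\LL^\infty A$ on $\Sp$, in $L^2(\nu\otimes\mathbb P)$, and satisfies
\[
\limsup_{\kappa\to\infty}\E\Big[\|GA^\sharp-B^\sharp\|^2+\|G^\infty A^\sharp-K(\rho\,\E A)-B^\kappa\|^2_{L^2(\Sp)}\Big]\le\varepsilon^2 .
\]
\end{proposition}

\begin{proof}
By linearity we may take $A=cH_T$, with $n=|T|$. For $x\in X$ let
\[
Y(x)=\kappa^{-1}\sum_{y\in\eta}g(x,y)A^\kappa(y)(\eta-\delta_y).
\]
On $\Sp$ this equals $G^\infty A^\sharp$. By \eqref{sum},
\begin{equation}\label{Y}
Y(x)=J_{n+1}\big[g(x,y)c(y)E_T(y;\mathbf y)\big]+J_n\big[K(\rho c\,E_T(\cdot;\mathbf y))(x)\big].
\end{equation}
For $\phi\in L^2(\nu\otimes\mu;\HH)$ and a tree $T'$, define
\[
\Xi^\kappa_{T'}\phi(x)=J_{|T'|+1}\big[\phi(x,y)e^{i\kappa\psi(x,y)}E_{T'}(y;\cdot)\big].
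\]
This map is bounded in mean square, uniformly in $\kappa$. If $\phi$ is a finite sum of terms $c'(x)e_k(y)$ with $c'$ continuous, then $\Xi[\phi(x,\cdot)H_{T'}]$ is a simple field $B$ and $B^\kappa=\Xi_{T'}^\kappa\phi$. Such sums are dense.

The first term of \eqref{Y} is $\Xi_T^\kappa(|g|c)$. It corresponds to the term $A(y)$ in $\beta_A$. For the second term we use Lemma \ref{wkb}, the $L^2$ bound for $J_n$, and dominated convergence in $\mathbf y$. There are three cases.
\begin{itemize}
\item If $T=\emptyset$, the second term is $K(\rho\,\E A)$. On $\bar\Omega$ it converges to the first term of $\LL A$.
\item If $T=\{(+,k,T')\}$, then $A^\flat(z,y)=c(z)e_k(y)H_{T'}$. The second term is $\Xi_{T'}^\kappa\phi+o(1)$, where $\phi$ is $e_k(y)$ times the limit in part 2 of the lemma for $\rho c$. This corresponds to the integral term in $\beta_A$.
\item Otherwise $\E A=0$ and $A^\flat=0$, and the second term tends to zero by part 3.
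\end{itemize}
Approximate these amplitudes by finite sums, and the deterministic term of $\LL A$ by a continuous function. This gives $B$, with the required estimate for $Y$ in $L^2(\nu)$.

It remains to compare $GA^\sharp$ with $Y$. The amplitudes $A_j^\sharp$ depend on $z_m$, so $(GA^\sharp)_m=(Y+R)(z_m)(\eta-\delta_{z_m})$ with a reaction term $R$. By \eqref{add} and \eqref{sum},
\[
R(x)=\sum_v\Big\{\kappa^{-1}J_n\big[g(x,y)c(y)E_T(y;\mathbf y)|_{y_v=x}\big]
+J_{n-1}\Big[\int g(x,y)c(y)E_T(y;\mathbf y)|_{y_v=x}\,d\mu(y)\Big]\Big\}.
\]
The first term is $O(\kappa^{-1})$ in mean square, because $|x-y|^{-1}$ is square integrable. In the second term the integral is uniformly bounded, and we claim that its phase is nonconstant in $y$ for almost all values of the other variables. If the root of $T$ has a child $w\ne v$, the phase is singular at $y=y_w$. Otherwise, up to a constant, the phase is one of
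\[
\psi(x,y)+\psi(y,x)=2|x-y|,\qquad \psi(x,y)-\psi(y,x)=-2\theta\cdot(x-y).
\]
This proves the claim. Hence $\int\E|R|^2d\mu\to0$, and the Mecke formula completes the proof.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Since $F:\HH\to\mathcal V$ is Lipschitz, $A_*\in L^2(\mu\otimes\mathbb P;\mathcal V)$. Choose a simple field $A$, with coefficients continuous in $\mathcal V$, within $\varepsilon$ of $A_*$ in this space. Take $B$ from Proposition \ref{trial}. As $Z(A_*)=h+\LL A_*$, we have $\|Z(A)-h-B\|\le C\varepsilon$, with $C$ independent of $\varepsilon$.

The vector $A^\sharp$ solves $A^\sharp=F(k+GA^\sharp)$ with $k=Z(A^\sharp)-GA^\sharp$. By Lemma \ref{law}, $\E\|Z(A^\sharp)-h-B^\sharp\|^2\to\|Z(A)-h-B\|^2$. Together with Proposition \ref{trial}, this gives $\limsup\E\|k-h\|^2\le C\varepsilon^2$. Lemma \ref{solve} and \eqref{flux} now control both $q-A^\sharp$ and its far field. Since $U_0^\infty=K(\rho\,\E A_*)$, we obtain
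\[
\limsup_{\kappa\to\infty}\E\Big[\|q-A^\sharp\|^2+\|U^\infty-U_0^\infty-B^\kappa\|^2_{L^2(\Sp)}\Big]\le C\varepsilon^2 .
\]
Apply Lemma \ref{law} to the test function evaluated at $A^\sharp$ and at $B^\kappa$, and let $\varepsilon\to0$. The limits are the averages of $\varphi$ at $A_*$ and at $\LL^\infty A_*$. Proposition \ref{ident} identifies them with the right sides of \eqref{near} and \eqref{far}.\qed

\section{Proof of Corollary \ref{cor}}\label{pcor}

(a) Let $L$ be the Lipschitz constant of $f$, and give $L^2(0,T)$ the weight $e^{-2(L+2)t}$. Put $\mathcal V=\{q\in H^1(0,T):q(0)=0\}$ and $Z(q)=-i(\dot q-f(q))$. By Gronwall's lemma and differentiable dependence on the forcing, $F=Z^{-1}$ satisfies conditions 1 and 3 of Definition \ref{adm}. Integration by parts gives
\[
\Im\langle q-q',Z(q)-Z(q')\rangle=\Re\langle q-q',\dot q-\dot q'-f(q)+f(q')\rangle\ge2|q-q'|^2 .
\]
So $F$ is admissible with $\gamma=1$.

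(b) The map $Z(q)=-iq-\Lambda(q)$ satisfies $\Im[(q-q')\overline{(Z(q)-Z(q'))}]\ge(1+\gamma)|q-q'|^2$. Hence it is a bi-Lipschitz $C^1$ diffeomorphism of $\mathbb C$, and its inverse is admissible.

Put $d_{mj}=|z_m-z_j|$. With probability $1-O(\kappa^{-1/2})$ all $d_{mj}$ exceed $\kappa^{-3/2}$. We work on this event, on which the balls are disjoint for large $\kappa$. The boundary condition reads $\mathcal B(U):=\partial_\nu U+a^{-1}(U+\Lambda(\kappa aU))=0$. If $U$ and $U'$ have the same incident wave and $w=U-U'$, Green's formula gives
\begin{equation}\label{green}
\kappa\|w^\infty\|^2_{L^2(\Sp)}+\gamma\kappa\|w\|^2_{L^2(\partial D)}\le\|\mathcal B(U)-\mathcal B(U')\|_{L^2(\partial D)}\|w\|_{L^2(\partial D)},
\end{equation}
where $D=\bigcup D_m$. This proves uniqueness. For $\Lambda(q)=i\gamma q$, the problem is solvable for all boundary data in $L^2$ \cite{M}. Estimate \eqref{green} is uniform along the segment from this linear law to $\Lambda$, so the continuation argument of the appendix gives existence.

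Let $U'$ be the Foldy--Lax field. Near $D_m$ it equals $E_m+Q_me^{i\kappa r}/(\kappa r)$, where $r=|x-z_m|$ and $E_m(z_m)=-iQ_m-\Lambda(Q_m)$. On $\partial D_m$,
\[
a\mathcal B(U')=E_m+a\partial_rE_m+iQ_me^{i\kappa a}+\Lambda(Q_me^{i\kappa a}+\kappa aE_m)
=O\big(a\kappa|Q_m|+a\sup\nolimits_{D_m}|\nabla E_m|\big).
\]
Lemma \ref{solve} gives $\sum|Q_m|^2\le CM$. By Cauchy--Schwarz,
\[
\|\mathcal B(U')\|^2_{L^2(\partial D)}\le Ca^2M\Big(\kappa^2+\sum_{m\ne j}\big(d_{mj}^{-2}+\kappa^{-2}d_{mj}^{-4}\big)\Big).
\]
On our event, the last sum has expectation $O(\kappa^4)$. By \eqref{green}, the two far fields differ by $O(a\kappa^2)=o(1)$ in $L^2(\Sp)$, in probability. Theorem \ref{main} gives the result.\qed

\section{Proof of Theorem \ref{inst}}\label{pinst}

In this section $c,C>0$ depend only on $f$ and $h$, while $c_b,C_b$ may also depend on $b$. The operator $\LL$ acts on the scalar space $\XX_0=L^2(\mu\otimes\mathbb P;\mathbb C)$.

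\subsection{Reduction to the limit dynamics}

For the law \eqref{dyn}, equation \eqref{tree} is the Lipschitz differential equation
\begin{equation}\label{ode}
\dot A=f(A)+i(h+\LL A),\qquad A(0)=0,
\end{equation}
in $\XX_0$. By \eqref{near}, the limit $N$ exists and $N(t,\tau)=\int_t^{t+1}\|A(s+\tau)-A(s)\|^2ds$. Condition \eqref{kerr} gives
\begin{equation}\label{diss}
\Re\big[(f(q)-f(q'))\overline{(q-q')}\big]\le-c|q-q'|^2 .
\end{equation}
For small $b$ we have $\|\LL\|\le C\sqrt b\le c/2$. Then $A$ is bounded, and any two solutions of the differential equation approach each other exponentially. This proves part 1.

By \eqref{diss}, the map $q\mapsto if(q)$ has a bi-Lipschitz inverse $F_0$, the steady response of one resonator. Its derivative is Lipschitz, and
\begin{equation}\label{F0}
\Im\big[(F_0(v)-F_0(v'))\overline{(v-v')}\big]\ge c|v-v'|^2 .
\end{equation}

\begin{proposition}\label{nosteady}
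There is $b_1$ such that, for every $b\ge b_1$,
\[
\inf_{A\in\XX_0}\|A-F_0(h+\LL A)\|>0 .
\]
\end{proposition}

The proposition implies part 2. Indeed, along \eqref{ode} it gives $\|\dot A\|=\|if(A)-h-\LL A\|\ge c_b$ at all times. Since the equation is autonomous and Lipschitz, $\|A(s+\tau)-A(s)\|\ge\frac\tau2\|\dot A(s)\|$ for a small $\tau$ independent of $s$.

To prove the proposition, take $b\ge20$ and $A\in\XX_0$. Write $V=h+\LL A=u+\xi$, with $u=\E V$, and suppose that $\varepsilon=\|A-F_0(V)\|\le1$. We shall reach a contradiction when $\varepsilon$ is small. None of the constants below depends on $A$.

\subsection{The intensity of an almost steady state}

Put $I=\E|\xi|^2$, and define $\Pi,\chi,\Sigma,P$ from $(u,I)$ and $F_0$ as in Definition \ref{transfer}. Also put
\[
d=\E\big(|\partial F_0(V)|^2+|\bar\partial F_0(V)|^2\big).
\]
By \eqref{F0}, both $\Im\chi$ and $d$ lie between $c$ and $C$. Since $\E F_0(\xi)=0$, the same inequality gives $\Pi=\alpha_0u$, with $\Im\alpha_0\ge c$ and $|\alpha_0|\le C$.

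The resonators are lossless: $F_0(v)=\alpha(|v|)v$, where $\alpha$ is nonconstant and $\Im\alpha=|\alpha|^2$. This has two consequences:
\begin{equation}\label{gain}
\Sigma=\Im\alpha_0\,|u|^2+\Im\chi\,I,\qquad d-\Im\chi=\tfrac12\,\E\big[|V|^2|\alpha'(|V|)|^2\big].
\end{equation}
The first follows from $|F_0(V)|^2=\Im(F_0(V)\bar V)$ and \eqref{ibp}. The second follows from $\partial F_0=\alpha+\frac12|v|\alpha'$, $|\bar\partial F_0|=\frac12|v||\alpha'|$ and $\Im\alpha'=2\Re(\bar\alpha\alpha')$.

Let $\sigma=b\Im\chi$ in $\Omega$ and $\sigma=b$ outside. Let $S(x,y)$ be the integral of $\sigma$ along the segment $[x,y]$. The kernel
\[
p(x,y)=\frac{\sigma(y)e^{-S(x,y)}}{4\pi|x-y|^2}
\]
is a Markov kernel on $\mathbb R^3$, symmetric with respect to $\sigma\,dx$. Write $p_\Omega$ for its restriction to $\Omega$. Its norm on $L^\infty(\Omega)$ and on $L^1(\Omega,\sigma dx)$ is at most $1-c_b$. Since $|P|^2=e^{-S}$ in $\Omega$,
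\[
\KK\phi(x):=\int\frac{|P(x,y)|^2}{|x-y|^2}\phi(y)\,d\mu(y)=p_\Omega(\phi/\Im\chi)(x).
\]

By \eqref{ibp}, $\partial_r\beta_A=2\pi i\rho\,[\chi\beta_A+r(A-F_0(V))^\flat]$. Duhamel's formula along rays gives, in the notation \eqref{xiA},
\begin{equation}\label{close}
\|\xi-\xi_A\|\le C_b\varepsilon,\qquad\text{while}\qquad\E|\xi_{A'}|^2=\KK\,\E|A'|^2\quad\text{for all }A'\in\XX_0 .
\end{equation}
In the same way $\|u-\tilde u\|\le C_b\varepsilon$, where $\theta\cdot\nabla\tilde u=2\pi i\rho\alpha_0\tilde u$ and $\tilde u=h$ upstream. In particular $|\tilde u|\le|h|$. Let $\ell(x)$ be the length of the part of the ray $\{x-r\theta:r>0\}$ inside $\Omega$. The function $s=\Im\alpha_0|\tilde u|^2/\Im\chi$ satisfies
\begin{equation}\label{source}
ce^{-Cb\ell}\le s\le Ce^{-cb\ell}.
\end{equation}
Define $\tilde I=\sum_{n\ge1}p_\Omega^ns$ in $\Omega$ and $\tilde I=0$ outside. Then $\tilde I=p_\Omega(\tilde I+s)\le C_b$. From \eqref{gain} and \eqref{close} we get $\|I-p_\Omega(I+s)\|_{L^1}\le C_b\varepsilon(1+\|A\|)$. Also $\|A\|^2\le C_b(1+\|I\|_{L^1})$. Together these give
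\begin{equation}\label{Itilde}
\|A\|\le C_b,\qquad\|I-\tilde I\|_{L^1(\Omega)}\le C_b\varepsilon .
\end{equation}

\subsection{A thick cloud amplifies perturbations}

\begin{lemma}\label{super}
There is $b_1$ such that, for $b\ge b_1$ and $\varepsilon\le c_b$, the largest eigenvalue $\lambda$ of $\phi\mapsto\KK(d\phi)$ satisfies $\lambda\ge1+c_b$.
\end{lemma}

\begin{proof}
We use the Dirichlet form
\[
\DD(\phi)=\frac12\iint\sigma(x)p(x,y)(\phi(x)-\phi(y))^2\,dx\,dy .
\]
Since $cb\le\sigma\le Cb$, Plancherel's theorem shows that $b\DD(\phi)$ is comparable to $\int\min(b^2,|k|^2)|\hat\phi(k)|^2dk$. In particular,
\begin{equation}\label{shift}
\|\phi(\cdot-r\theta)-\phi\|_{L^2}^2\le C(r^2+b^{-2})\,b\DD(\phi).
\end{equation}

\emph{Step 1: $\DD(\tilde I)\le C$.} If $x\in\Omega$ and $\ell(x)<r$, then $x-r\theta\notin\Omega$. So \eqref{shift} bounds $\int_{\Omega\cap\{\ell<r\}}\tilde I^2$ by $C(r^2+b^{-2})b\DD(\tilde I)$. Integrating against $b^2e^{-cbr}dr$ and using \eqref{source}, we get $\int_\Omega\sigma s\tilde I^2\le C\DD(\tilde I)$. We also have $\int_\Omega\sigma s\le C$. Symmetry of $p$ and the inequality $p_\Omega\tilde I\le\tilde I$ now give
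\[
\DD(\tilde I)=\int_\Omega\sigma\tilde I\,p_\Omega s\le\int_\Omega\sigma s\tilde I\le C\DD(\tilde I)^{1/2}.
\]

\emph{Step 2: for large $b$, $\tilde I\ge c$ on a set of volume at least $c$.} Take a smooth function $0\le\phi_0\le1$, supported in $\{|x+\theta|\le1/10\}$ and equal to one on $\{|x+\theta|\le1/20\}$. Define
\[
H=\phi_0\ \text{ outside }\Omega,\qquad H=\sum_{n\ge0}p_\Omega^n\,p(\phi_01_{\Omega^c})\ \text{ in }\Omega .
\]
Then $H=pH$ in $\Omega$, so the Dirichlet principle gives $\DD(H)\le\DD(\phi_0)\le C/b$.

For small $r$, the set $\Omega_r=\{x\in\Omega:\ell(x)<r,\ |x+\theta|<1/40\}$ has volume at least $cr$, and $H(\cdot-r\theta)=1$ on it. By \eqref{shift}, $\int_{\Omega_r}(1-H)^2\le C(r^2+b^{-2})$. Fix $r$ small and take $b\ge1/r$. Then $H\ge1/2$ on at least half of $\Omega_r$.

It now suffices to prove that $p_\Omega s\ge c\,p(\phi_01_{\Omega^c})$ in $\Omega$, since this implies $\tilde I\ge cH$. Let $\Gamma=\{y\in\partial\Omega:\theta\cdot y\le-9/10\}$. At points of $\Omega$ within $2/b$ of $\Gamma$ we have $\ell\le C/b$, and hence $s\ge c$. If $\operatorname{dist}(x,\Gamma)<1/b$, this gives $p_\Omega s(x)\ge c$, as required.

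Suppose instead that $\operatorname{dist}(x,\Gamma)\ge1/b$. Consider a ray from $x$ that reaches a point $y\in\operatorname{supp}\phi_0\setminus\Omega$. It leaves $\Omega$ at a point $y_0$ with $y\cdot y_0\ge1$, so $y_0\in\Gamma$. Conditioned on this direction, the kernel $p(x,\cdot)$ gives mass $e^{-S(x,y_0)}$ to the part of the ray beyond $y_0$. It gives mass at least $(e^c-1)e^{-S(x,y_0)}$ to the segment of length $1/b$ just before $y_0$, on which $s\ge c$. Integration over directions proves the claim.

\emph{Step 3: the eigenvalue.} Take $\varepsilon\le c_b$. By \eqref{Itilde} and Step 2, there is a set of volume at least $c$ on which
\[
|u|\le2|h|,\qquad \tilde I\ge c,\qquad \tilde I/2\le I\le2\tilde I .
\]
The function $|v||\alpha'(|v|)|$ is bounded below on some fixed annulus. At points of the above set, the Gaussian density of $V$ on that annulus is at least $c/I$. Thus \eqref{gain} gives $(d-\Im\chi)\tilde I^2\ge c$ on this set, and $d\ge\Im\chi$ everywhere.

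The operator $\phi\mapsto\KK(d\phi)$ is compact and self-adjoint on $L^2(\Omega,(\sigma d/\Im\chi)dx)$. Its Rayleigh quotient at $\tilde I\Im\chi/d$ is
\[
1+\frac{\int_\Omega\sigma(1-\Im\chi/d)\tilde I^2-\DD(\tilde I)}{\int_\Omega\sigma(\Im\chi/d)\tilde I^2}.
\]
The numerator is at least $cb-C$, and the denominator is at most $C_b$. Choosing $b_1$ large proves the lemma.
\end{proof}

\subsection{End of the proof of Proposition \ref{nosteady}}

The kernel of $\KK$ is symmetric and lies between $c_b$ and $C_b|x-y|^{-2}$. Hence there is a positive eigenfunction, $\KK(d\phi)=\lambda\phi$, which we normalize in $L^1$. It satisfies $c_b\le\phi\le C_b$. The upper bound holds because the fourth iterate of the kernel is bounded.

For $n\ge0$, let $\E_n$ be conditional expectation given the variables $\zeta_{k,T}$ for which $T$ has height less than $n$. The empty tree has height zero, and we set $\E_{-1}=0$. The operator $\E_n$ fixes $H_T$ if $T$ has height at most $n$, and annihilates it otherwise. Therefore $\E_{n+1}\Xi=\Xi\,\E_n$. For $n\ge-1$ put
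\[
w_n(x)=\E|A-\E_nA|^2,\qquad v_n(x)=\E|\xi-\E_{n+1}\xi|^2,\qquad W_n=\int_\Omega w_n .
\]
The functions $w_n$ decrease in $n$, and $W_n\to0$. By \eqref{close} and \eqref{Itilde}, $\|v_n-\KK w_n\|_{L^1}\le C_b\varepsilon$ uniformly in $n$.

Under the conditioning $\E_{n+1}$, the variable $V$ is circular Gaussian with variance $v_n$. Since $F_0$ is bi-Lipschitz,
\[
\E|F_0(V)-\E_{n+1}F_0(V)|^2\ge cv_n .
\]
For a second bound, project onto $\xi-\E_{n+1}\xi$ and its conjugate. Gaussian integration by parts and the Lipschitz continuity of the derivative of $F_0$ give
\[
\E|F_0(V)-\E_{n+1}F_0(V)|^2\ge v_n\,\E\big(|\E_{n+1}\partial F_0(V)|^2+|\E_{n+1}\bar\partial F_0(V)|^2\big)\ge v_n\big(d-C\min(1,v_n)\big).
\]
In both bounds, the left side differs from $w_{n+1}$ by at most $C_b\varepsilon$ in $L^1$. The first bound therefore yields
\begin{equation}\label{nojump}
W_{n+1}\ge c_bW_n-C_b\varepsilon .
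\end{equation}
Integrate the second bound against $\phi$. The function $v\min(1,v)$ is Lipschitz and at most $v^{4/3}$, and $\|\KK w\|_{L^{4/3}}\le C_b\|w\|_{L^1}$. We obtain
\[
\int\phi w_n\ge\int\phi w_{n+1}\ge\lambda\int\phi w_n-C_bW_n^{4/3}-C_b\varepsilon .
\]
By Lemma \ref{super}, $W_n\le C_b(W_n^{4/3}+\varepsilon)$. So there are $\delta_b,C_b'>0$ such that each $W_n$ is either at most $C_b'\varepsilon$ or at least $\delta_b$.

Finally, $h=V-\LL A$ and $|V|\le C|F_0(V)|$, so $|h|\le C_b(\|A\|+\varepsilon)$. As $h\ne0$, we have $W_{-1}\ge c_b$ for small $\varepsilon$. The sequence thus starts at or above $\delta_b$, and \eqref{nojump} prevents it from passing to a value at most $C'_b\varepsilon$ when $\varepsilon$ is small. This contradicts $W_n\to0$. Proposition \ref{nosteady} and Theorem \ref{inst} are proved.\qed

\section{Appendix: Proof of Lemma \ref{solve}}

Let $0\le s\le1$, and suppose that $q=F(k+sLq)$ and $q'=F(k'+sLq')$. By \eqref{mono},
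\[
(1+\gamma)\|q-q'\|^2\le\|q-q'\|\,\|k-k'\|+s\|q-q'\|^2-s\mathcal R(q-q').
\]
Hence $\|q-q'\|\le\gamma^{-1}\|k-k'\|$ for every $s$. For $s=1$ we obtain the stated estimate, and with it uniqueness.

For $s=0$ the equation is solvable for every $k$. Suppose that this is true at $s$, with solution map $\mathcal S_s$, which is $\gamma^{-1}$-Lipschitz. The equation at $s'$ reads $q=\mathcal S_s(k+(s'-s)Lq)$. The right side is a contraction when $|s'-s|\,\|L\|<\gamma$. Finitely many such steps reach $s=1$.\qed

\end{document}
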